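# Measuring Hermitian Young Operators with $\tilde O(n^{3/2})$ Quantum Gates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct quantum circuits with $\tilde O(n^{3/2})$ gates for the Fourier transform over the symmetric group $S_n$ and for the Schur transform of $n$ quarks with any number of colors. The best previous bound for the Fourier transform is $\tilde O(n^{5/2})$.

## 1 Introduction

The color space $V^{\otimes n}$ of $n$ quarks, $V=\mathbb C^N$, is an orthogonal sum of irreducible $\mathrm{SU}(N)$-invariant subspaces labeled by standard Young tableaux $\Theta$. Keppeler and Sjödahl [1] constructed the corresponding Hermitian projectors $P_\Theta$, which are Thrall's seminormal idempotents [2]. Their purpose was to replace non-orthogonal color bases by orthogonal multiplet bases. In order to profit from such a basis one has to transform states into it. In QCD this is done with Wigner $6j$ symbols [3] or with the Fourier transform over $S_n$ [4].

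The same change of basis is a basic subroutine of quantum computation, where it is called the Schur transform [5]. On states with $n$ distinct colors it reduces to the quantum Fourier transform over $S_n$. Beals [6] gave the first circuit of polynomial size for the latter, and Kawano and Sekigawa [7] improved it. Bruinsma, Grinko and Ozols [8] obtained $\tilde O(n^3)$ gates, and Rajakumar, Rathore and Zhou [9] recently reached $\tilde O(n^{5/2})$. Schur transforms for large $N$ are treated in Refs. [10, 11]. Circuits which permute boxes one at a time face a natural barrier at $n^2$, the number of adjacent transpositions in a typical permutation.

Our main result, Theorem 8, is that both transforms can be carried out with $\tilde O(n^{3/2})$ one- and two-qubit gates. The bound holds for all input states and uses no quantum random access memory. There are two main ingredients. First, exchanging a symmetrizer with an antisymmetrizer is a free-fermion operation, and we implement it with $\tilde O(\sqrt n)$ gates, however many lines are involved. Second, Hermitian Young operators allow us to compress $n$ lines into few antisymmetrizers, move these, and decompress afterwards.

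Several ideas have antecedents. Moving tableaux through each other is a unitary version of tableau switching [12]. The exchange is an odd reflection, familiar from Lie superalgebras and their Yangians [13]. Related product formulas occur in probabilistic Robinson–Schensted correspondences [14], and Cauchy matrices for single boxes appear in Ref. [8]. The reduction of the Schur transform to the Fourier transform follows Refs. [10, 11].

Sec. 2 collects the representation theory we need. Sec. 3 treats the exchange and Sec. 4 the compression. In Sec. 5 we decompose induced representations, and in Sec. 6 we prove the main theorem and give some consequences. The calculation behind the exchange formula is in the Appendix.

## 2 Young's orthogonal form

For the facts recalled here see Ref. [15]. The content of a box is its column number minus its row number. A skew diagram $D$ with $h$ boxes defines a representation $S^D$ of $S_h$. It has an orthonormal basis $v_\Theta$, labeled by standard tableaux, in which $s_i=(i\ \,i{+}1)$ acts by

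$$
s_iv_\Theta=\frac1d\,v_\Theta+\sqrt{1-\frac1{d^2}}\;v_{s_i\Theta}. \tag{1}
$$

Here $d$ is the content of the box containing $i+1$ minus that of the box containing $i$. Cutting tableaux in two gives the restriction to a Young subgroup,

$$
S^{\lambda/\mu}=\bigoplus_\kappa S^{\kappa/\mu}\otimes S^{\lambda/\kappa}.
$$

For Young diagrams $\lambda$ the $S^\lambda$ are the irreducible representations. Given $u,v\in S^\lambda$, let $E(u,v)\in\mathbb C[S_h]$ be the element acting as $|u\rangle\langle v|$ on $S^\lambda$ and as zero on the other irreducibles. Then $P_\Theta=E(v_\Theta,v_\Theta)$. We write $R_\lambda$ and $C_\lambda$ for the tableaux filled row by row and column by column, and $\lambda'$ for the transposed diagram.

Let $S^\alpha\circ S^\beta$ be the representation induced from $S^\alpha\otimes S^\beta$. The rules of Young and of Littlewood and Richardson imply the following, where $\unlhd$ is the dominance order.

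* **(A)** If $S^\kappa$ occurs in $S^\mu\circ S^\nu$, then $\mu\subseteq\kappa$ and $\kappa'\unlhd\mu'+\nu'$. Each row of $\kappa/\mu$ has at most $\nu_1$ boxes, and each column has at most $\nu_1'$.
* **(B)** If $S^\kappa$ contains a non-zero vector antisymmetric in the columns of $C_\lambda$, then $\kappa'\unrhd\lambda'$. For $\kappa=\lambda$ such a vector is a multiple of $v_{C_\lambda}$. The transposed statement holds for vectors symmetric in the rows of $R_\lambda$.

Suppose that $\alpha$ has at most $r$ rows and $\beta$ at most $w$ columns. Attach $\alpha$ to the right of a rectangle and $\beta$ below it, and call the resulting skew diagram $\alpha\oplus\beta$. For a large integer $M$, the rectangle may be $r\times(w+M)$, the *wide picture*, or $(r+M)\times w$, the *tall picture*. Both pictures have the same content differences and hence the same matrices (1).

**Lemma 1.** *Identify the standard tableaux of $\alpha\oplus\beta$ with the induced basis of $S^\alpha\circ S^\beta$. This identification is within $O(h^2/M)$ of a unitary intertwiner, where $h=|\alpha|+|\beta|$.*

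*Proof.* By (1) the generators of the two representations $\rho_1,\rho_2$ differ by $O(1/M)$, so all group elements differ by $O(h^2/M)$. Average $\rho_1(g)\rho_2(g)^{-1}$ over the group and take the unitary factor of the polar decomposition. ∎

## 3 Strips, free fermions and circuits

A *horizontal strip* is a skew diagram with at most one box per column. A *vertical strip* has at most one box per row. Describe a standard tableau of a strip by its sequence $z$ of contents. A horizontal strip with $a$ boxes and a vertical strip with $b$ boxes carry, respectively, the unit vectors

$$
\frac1{\sqrt{a!}}\sum_z\prod_{i<j}\Big(1+\frac1{z_j-z_i}\Big)^{1/2}v_z,\qquad
\frac1{\sqrt{b!}}\sum_z\prod_{i<j}\operatorname{sgn}(z_j-z_i)\Big(1-\frac1{z_j-z_i}\Big)^{1/2}v_z. \tag{2}
$$

By (1) the first is symmetric and the second antisymmetric. The sums may run over all orderings of the contents, since non-standard orderings have coefficient zero.

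A *strip tableau* $Z$ builds a skew diagram by adding strips one after another. Empty strips are allowed. Its vector $v_Z$ is the tensor product of the vectors (2). For prescribed kinds and sizes of the strips, the $v_Z$ form an orthonormal basis of the vectors in $S^D$ with the corresponding symmetries.

An *exchange* of two neighboring strips is the permutation which interchanges their two intervals of positions. We only exchange strips of opposite kind. Their union contains no $2\times2$ square, so its contents are distinct.

**Lemma 2.** *Let a horizontal strip with $a$ boxes and a vertical strip with $b$ boxes form a skew diagram with contents $x_1<\dots<x_h$. For either order of the strips, identify the tableau whose vertical strip has contents $x_{i_1}<\dots<x_{i_b}$ with $e_{i_1}\wedge\dots\wedge e_{i_b}\in\bigwedge^b\mathbb C^h$. Put*

$$
p_i=\prod_{j\ne i}\Big(1+\frac1{x_i-x_j}\Big),\qquad q_i=\prod_{j\ne i}\Big(1+\frac1{x_j-x_i}\Big).
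$$

(i) *The exchange which takes the vertical strip from first to second place acts as $\bigwedge^bU$, where $U$ is the orthogonal matrix*

$$
U_{ji}=\frac{\sqrt{p_jq_i}}{x_j-x_i+1}, \tag{3}
$$

*with $U_{ji}=-1$ when the denominator vanishes.*

(ii) *Let the horizontal strip come first, with $a\ge1$. Antisymmetrizing the last $b+1$ positions acts as $\sqrt{h/(a(b+1))}$ times exterior multiplication by the unit vector $\omega=\sum_i\sqrt{p_i/h}\;e_i$.*

The proof is in the Appendix. For instance, the contents $-2,0,2$ give

$$
U=\frac18\begin{pmatrix}3\sqrt5&-3\sqrt2&-1\\ \sqrt{10}&6&-3\sqrt2\\ 3&\sqrt{10}&3\sqrt5\end{pmatrix}.
$$

We call the partial isometry $v\mapsto\omega\wedge v$ a *transfer*, and apply it only to vectors whose norm it preserves. Like the exchange, it is given by an element of the group algebra which does not depend on the diagram.

We now turn to circuits. They consist of one- and two-qubit gates on arbitrary qubits, and work qubits start and end in $|0\rangle$. Errors are measured in operator norm. The symbol $\tilde O$ hides powers of $\log(n/\varepsilon)$, where $\varepsilon$ is the final error. We take $M=\mathrm{poly}(n)/\varepsilon$ and perform each step to accuracy $\varepsilon/\mathrm{poly}(n)$, so all numbers have $\tilde O(1)$ digits.

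A list of $g$ such numbers can be sorted, compacted or prefix-summed, and its inversions counted, with $\tilde O(g)$ gates by means of sorting networks, cf. Ref. [16]. A bijection which can be computed in both directions can be applied in place at the same cost. All lists are padded to fixed capacities. The exact computation never exceeds these capacities, so the errors of the individual steps simply add.

We store a strip as the list of its *segments*, i.e. its maximal runs of adjacent boxes. Each segment ends in a corner of the outer diagram. Hence a strip has no more segments than that diagram has corners.

**Lemma 3.** *Exchanges or transfers on disjoint pairs of neighboring strips, with at most $g$ strips and segments in total, can be performed together with $\tilde O(g)$ gates.*

*Proof.* Consider one exchange. The components of the union $D$ of the two strips are ribbons. Their contents fill intervals $[l_i,y_i-1]$, where $1\le i\le t\le g$ and $l_1<y_1<l_2<\dots<y_t$. The weight $q$ vanishes except at the contents $l_i$, and $p$ vanishes except at the $y_j-1$. Thus $U$ consists of isolated entries $-1$ and the orthogonal $t\times t$ block

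$$
\hat U_{ji}=\frac{\sqrt{\hat p_j\hat q_i}}{y_j-l_i},\qquad
\hat p_j=\frac{\prod_k(y_j-l_k)}{\prod_{k\neq j}(y_j-y_k)},\qquad
\hat q_i=\frac{\prod_k(y_k-l_i)}{\prod_{k\ne i}(l_k-l_i)}.
$$

A ribbon can be divided between the strips in exactly two ways, which differ in one end box. We therefore recode the two strips as a description of $D$ and $t$ occupation bits. Removing the other boxes from the wedge products produces signs, which are found by prefix sums. It remains to apply the exterior powers of $\hat U$ to $t$ fermionic modes. Since $D$ does not change, anything computed from it can be uncomputed afterwards.

Call a one-particle matrix *elementary* if it permutes the modes or is a direct sum of orthogonal matrices of size at most two. Its exterior powers cost $\tilde O(1)$ gates per mode. Indeed, a rotation of neighboring modes is a two-qubit gate, and the sign of a permutation is obtained by counting inversions among the occupied modes. We approximate $\hat U$ by $\tilde O(1)$ elementary matrices on $\tilde O(t)$ modes, with the additional modes empty at both ends. For this we use a multipole expansion [17], cf. also Ref. [18].

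For each pair $(l_i,y_j)$ take the coarsest dyadic scale at which the intervals $I\ni l_i$ and $J\ni y_j$ are neither equal nor adjacent. This partitions $\hat U$ into blocks $J\times I$. There are $\tilde O(1)$ scales, and $J$ is displaced from $I$ by $\pm2$ or $\pm3$ interval lengths. For fixed scale and displacement the blocks have disjoint rows and disjoint columns. If $c$ is the center of $I$, then

$$
\frac1{y-l}=\sum_{k\ge0}\frac{(l-c)^k}{(y-c)^{k+1}},\qquad \Big|\frac{l-c}{y-c}\Big|\le\frac13 .
$$

The entries of a block have a common sign, and the block has norm at most one because $\hat U$ is orthogonal. By entrywise comparison, the $k$th term of the block is a rank-one matrix of norm at most $2\cdot3^{-k}$. To the required accuracy, therefore,

$$
\hat U=U_1+\dots+U_K,\qquad K=\tilde O(1),
$$

where each $U_k$ consists of rank-one blocks $\sigma\,\xi\eta^T$ on disjoint rows and columns, with unit vectors $\xi,\eta$ and $0\le\sigma\le2$. All these data can be computed with $\tilde O(t)$ gates. In particular, the sums $\log\hat p_j$ and $\log\hat q_i$ follow from the same expansion of the logarithm, using the power sums of the points in each dyadic interval.

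The matrix $U_k/2$ is a corner of a product of $O(\log t)$ elementary matrices on $2t$ modes. To see this, rotate each $\eta$ to a coordinate vector along a binary tree. Damp this mode by $\sigma/2$, and all remaining modes completely, by rotating into auxiliary modes. Then permute, and rotate to $\xi$. Next take $K$ copies of the modes, spread the particle uniformly over them, apply the $k$th product in the $k$th copy, and undo the spreading. The result has the corner $\hat U/(2K)$.

Damp this corner to $\sin\!\big(\frac{\pi}{4\ell+2}\big)\hat U$ with $\ell=O(K)$. Oblivious amplitude amplification [19] now yields $\hat U$ from $2\ell+1$ uses of this matrix and its inverse, interleaved with diagonal signs. A truncation error $\delta$ changes the result by at most $\mathrm{poly}(K)\sqrt\delta$, and exterior powers multiply this by at most $t$.

For a transfer, rotate $\omega$ to the first mode, flip its bit, and rotate back. For several pairs of strips, list their modes consecutively and carry out the construction for the direct sum of their matrices. ∎

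## 4 Blocks and compression

We call a map *natural* if it has the form

$$
v\longmapsto\sum_\zeta|\zeta\rangle\otimes X_\zeta v, \tag{4}
$$

where the $X_\zeta$ are elements of the group algebra which do not depend on the diagram $D$. The register holding $\zeta$ is the *archive*. Natural maps commute with all intertwiners.

An interval of positions is a *block of shape $\nu$ in row form* if the state lies in the image of the Hermitian Young operator $P_{R_\nu}$ acting on these positions. It is stored as a sequence of horizontal strips of sizes $\nu_1,\nu_2,\dots$. The *column form* is defined in the same way with $P_{C_\nu}$ and vertical strips. A single horizontal strip is a block. By (1), detaching the first rows from a block in row form leaves a block.

Suppose that $\nu$ fits into a $k\times L$ rectangle. We can *turn* the block from row form into column form with $O(kL)$ exchanges and transfers. Append $L$ empty vertical strips and move them to the front, one after another. When the $j$th of them meets the $i$th horizontal strip, perform a transfer before the exchange if $(i,j)\in\nu$. In $S^\nu$ itself the two strips then form the hook of the box $(i,j)$. This is a single ribbon, so each step takes one basis vector to another, up to sign, and $v_{R_\nu}$ ends as $\pm v_{C_\nu}$. All steps are natural. Hence on any block they preserve the norm and act as $\pm E(v_{C_\nu},v_{R_\nu})$.

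We say that $D$ is *admissible of size $n$* in two cases:

* $D$ is a Young diagram with at most $n$ boxes. We then set $r=0$.
* $D=\alpha\oplus\beta$ as in Sec. 2, with $|\alpha|+|\beta|+rw\le n$.

Put $m=\lceil\sqrt n\,\rceil$. Every strip in an admissible diagram has $O(m)$ segments, so a single exchange or transfer costs $\tilde O(m)$ gates.

**Lemma 4** (Fusion). *Consider two neighboring blocks in row form in an admissible diagram of size $n$. Let each of their shapes fit into a $k\times L$ rectangle, with $kL=O(n)$. Suppose that the corners of the diagram $\mu$ filled before the blocks, including the rectangle, are available in a register. Then the natural isometry*

$$
v\longmapsto\sum_{\nu,Z}|Z\rangle\otimes E(v_{R_\nu},v_Z)\,v \tag{5}
$$

*can be performed with $\tilde O(kLm)$ gates. Here $Z$ runs over the strip tableaux of shape $\nu$ with the same strip sizes as the two blocks. The result is one block, whose shape fits into a $2k\times2L$ rectangle.*

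*Proof.* Let $X$ denote the two blocks, occupying $\lambda/\mu$. In a work register write down a strip tableau of $\mu$, the *background*, to be specified below. Move $X$ to the front through the background. It passes vertical strips in row form and horizontal strips in column form, and we turn it as needed. Back in row form, $X$ is now a strip tableau $Z$ of a Young diagram $\nu$. Move $Z$ to the archive and put the rows of $\nu$ in its place. Finally move this new block back through the background.

The middle step applies $E(v_{R_\nu},v_Z)$ to the first positions of a vector in $S^\lambda$. Conjugation by the permutation which moved $X$ gives the same operator on the original positions of $X$. This is (5). In particular the background is restored and can be erased.

It remains to choose the background and count gates. On both trips $X$ has at most $2kL$ boxes, and at most $2k$ or $2L$ strips according to its form. Under the permutations of any subset of its positions, only shapes inside a $2k\times2L$ rectangle occur. Fact (A) therefore gives the following.

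> (∗) Let an initial part of the current tableau have shape $\kappa$. Suppose it consists of some strips of $X$ and the background strips which originally filled $\bar\mu\subseteq\mu$. Then $\bar\mu\subseteq\kappa$. The columns of $\kappa/\bar\mu$ have at most $2k$ boxes, and its rows at most $2L$.

*Case 1: $k,L\le m$.* Assume $r\le m$. Otherwise $w\le m$, and we use the transposed construction. Work in the wide picture. As background take the first $m$ rows of $\mu$, followed by the columns of the remainder, of which there are at most $m$. Send the background strips through $X$ in a pipeline, each one step behind the previous one. This takes $O(m)$ layers of simultaneous exchanges. We claim that each layer involves only $O(kL)$ segments.

A background strip $Y$ was originally the first row or column of the part of $\mu$ inside some quadrant $Q$, and the earlier strips filled $\mu\setminus Q$. By (∗), the boxes of $Y$ outside $Q$ always lie in $\lambda/\mu$. Different strips are disjoint, so there are at most $2kL$ such boxes altogether. Again by (∗), the part of $Y$ inside $Q$ meets at most $2k+1$ rows if $Y$ is horizontal, and at most $2L+1$ columns if $Y$ is vertical. A layer involves at most $2L$ horizontal or $2k$ vertical background strips. This proves the claim.

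We keep $X$ and the strips currently crossing it in one list of capacity $O(kL)$. In each layer at most one strip enters this list and at most one leaves. By Lemma 3 all layers together cost $\tilde O(kLm)$ gates. Turning $X$ costs the same, since every subdiagram of $\lambda$ has $O(m)$ corners.

*Case 2: $L>m$.* Then $k=O(m)$. Use the wide picture if $r\le k$ and the tall picture otherwise. As background take the first $k$ rows, followed by the slabs formed by rows $j+1,\dots,2j$, for $j=k,2k,4k,\dots$. Fill each slab column by column. In the tall picture the $M$ extra rows are not counted in this numbering, and belong to the slab containing row $r$. In either picture slab $j$ has at most $n/j$ columns.

While $X$ crosses slab $j$, (∗) shows that the diagrams involved have all their column lengths in

$$
[0,\,2j+2k]\;\cup\;[M,\,M+2j+2k].
$$

They thus have $O(j)$ corners. There are at most $2kn/j$ exchanges, so the slab costs $\tilde O(kn)$ gates. There are $O(\log n)$ slabs, and $kn\le kLm$.

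After the slabs have been crossed, the diagrams involved have at most $3k$ rows. Turning $X$ and crossing the first $k$ rows takes $O(kL)$ operations on $O(k)$ segments each, which is again $\tilde O(kLm)$ gates.

*Case 3: $k>m$.* Transpose the construction and the counting of Case 2. ∎

**Lemma 5** (Compression). *Let $D$ be admissible of size $n$, and let all constituents of $S^D$ have at most $W$ columns, where $1\le W\le n$. There is a natural isometry which takes Young's basis of $S^D$ to superpositions of tableaux with at most $4W$ strips, all vertical. It can be performed with $\tilde O(n^{3/2})$ gates.*

*Proof.* We proceed in stages $L=1,2,4,\dots$. At the start of stage $L$ the tableau consists of horizontal strips with sizes in $(L/2,L]$, followed by the blocks finished in earlier stages. For $L=1$ these strips are the individual boxes. There are at most $2n/L$ of them, and we pad their number to a power of two with empty strips.

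Combine the strips along a binary tree. A group of $k$ input strips is converted into a list $F$ of horizontal strips with sizes in $(L,2L]$, followed by one block $B$ whose shape fits into a $k\times L$ rectangle. Counting boxes shows that $F$ has at most $k$ members. For $k=1$ the list is empty and $B$ is the input strip.

To combine two groups $F_1B_1F_2B_2$, turn $B_1$ into column form, move it past $F_2$, and turn it back. Fuse $B_1$ with $B_2$. Detach the rows longer than $L$ from the new block and append them to $F_1F_2$, recording the lengths of the three lists in the archive. This is a natural isometry, and by Lemmas 3 and 4 it costs $\tilde O(kLm)$ gates.

A level of the tree has $O(n/(kL))$ nodes and hence costs $\tilde O(nm)$ gates. The diagrams $\mu$ needed in Lemma 4 are obtained by processing the nodes from left to right and updating one list of corners. This costs $\tilde O(m)$ gates per strip, and a reverse scan clears the list.

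At the root we turn $B$ into $L$ vertical strips and pass $F$ to the next stage. No row longer than $W$ can arise, so $F$ is empty once $L\ge W$. At this point there are $1+2+\dots+L<4W$ vertical strips. All stages together have $O(\log^2n)$ levels. ∎

## 5 Induced representations

A *reduction* of a representation $\mathcal H$ of $S_h$ is an isometric intertwiner

$$
\mathcal H\longrightarrow\Big(\bigoplus_\lambda S^\lambda\Big)\otimes\mathcal G .
$$

The first factor is written in Young's basis, and $\mathcal G$ is any register on which the group acts trivially. In what follows the diagrams $\alpha,\beta$ are held in quantum registers. The circuits depend only on the stated bounds for them.

**Lemma 6.** *Let $\alpha$ have at most $r$ rows, and let $\alpha$ and $\beta$ have at most $w$ columns. Assume $|\alpha|+|\beta|\le n$ and $rw=O(n)$. Then $\tilde O(n^{3/2})$ gates suffice for*

(i) *a reduction of $S^\alpha\circ S^\beta$;*

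(ii) *an isometric intertwiner $S^\lambda\to S^\alpha\circ S^\beta$, if $\alpha$ consists of the first $r$ rows of $\lambda$ and $\beta$ of the remaining rows.*

*Proof.* By Lemma 1 we may replace $S^\alpha\circ S^\beta$ by $S^D$, where $D=\alpha\oplus\beta$ is admissible of size $O(n)$. Let $\Lambda$ be its outer diagram in the wide picture. Fill the rectangle with its $r$ rows, and apply the permutation which moves the positions of $D$ to the front. This defines a reduction

$$
\Phi:\ S^D\longrightarrow S^\Lambda=\bigoplus_\lambda S^\lambda\otimes S^{\Lambda/\lambda},
$$

in which the second factor is stored as a tableau with $r$ horizontal strips.

On tableaux with $O(w)$ vertical strips, $\Phi$ consists of $O(rw)=O(n)$ exchanges. Every intermediate diagram consists of some full rows of the rectangle, with a Young diagram attached to the right and another attached below. These have at most $n$ boxes and $2w$ columns, so there are $O(\min(m,w))$ corners. Hence on such tableaux $\Phi$ costs $\tilde O(n^{3/2})$ gates.

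By (A) all constituents of $S^D$ have at most $2w$ columns. Let $\mathcal C$ be the compression of Lemma 5 for this bound. Since $\mathcal C$ is natural,

$$
\mathcal C\,\Phi=(1\otimes\Phi)\,\mathcal C .
$$

On the left $\mathcal C$ acts on the factor $S^\lambda$, and on the right it acts on $S^D$. We may therefore compress in $D$, apply $\Phi$ to the vertical strips, and run the compression circuit backwards in $\lambda$. The last step clears the archive. This proves (i).

For (ii), take the strip tableau of $D$ whose $j$th strip is the union of the $j$th columns of $\alpha$ and $\beta$. Its vector $u$ is antisymmetric in the columns of $C_\lambda$, because $\lambda'=\alpha'+\beta'$. By (A) and (B),

$$
\Phi u=v_{C_\lambda}\otimes\chi
$$

for some unit vector $\chi$. We prepare $\chi$ by applying the exchanges to $u$ and erasing the known first factor. The image of $\Phi$ is invariant under the group, so it contains $S^\lambda\otimes\chi$. Running (i) backwards on $v\otimes\chi$ gives the required intertwiner. ∎

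**Lemma 7.** *A reduction of the left regular representation of $S_n$ can be performed with $\tilde O(n^{3/2})$ gates.*

*Proof.* We first reduce $S^\alpha\circ S^\beta$ for arbitrary $\alpha,\beta$ with at most $n$ boxes in total. A basis vector of an induced product with several factors is a list of tableaux with disjoint entries. An intertwiner on one or two of the factors induces an intertwiner on the whole product. We apply it by temporarily replacing the entries of these factors by their ranks.

For $j=0,1,2,\dots$, split off the piece of $\alpha$ formed by rows $2^j,\dots,2^{j+1}-1$. At step $j$ the remaining diagram has at most $n/2^j$ columns, so Lemma 6 (ii) applies with $r=2^j$. Do the same for $\beta$.

Now merge all pieces into one diagram, in order of decreasing $j$. When a piece with index $j$ is added, the diagram built so far has at most

$$
\sum_{i\ge j}\frac{2n}{2^i}\le\frac{4n}{2^j}
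$$

columns, by (A). Thus Lemma 6 (i) applies with $r=2^j$ and $rw=O(n)$. Altogether we have used Lemma 6 only $O(\log n)$ times.

Finally, $\mathbb C[S_n]=\mathbb C[S_{\lfloor n/2\rfloor}]\circ\mathbb C[S_{\lceil n/2\rceil}]$, and a permutation is factored accordingly by sorting. Reduce the two factors recursively and then reduce $S^\alpha\circ S^\beta$. The cost satisfies

$$
T(n)\le2T(\lceil n/2\rceil)+\tilde O(n^{3/2}),
$$

and hence $T(n)=\tilde O(n^{3/2})$. ∎

## 6 The Fourier and Schur transforms

For standard tableaux $\Theta,\Xi$ of the same shape $\lambda$, the vectors

$$
e_{\Theta\Xi}=\sqrt{\frac{\dim S^\lambda}{n!}}\sum_{g\in S_n}\langle v_\Theta,\,g\,v_\Xi\rangle\,|g\rangle
$$

form an orthonormal basis of $\mathbb C[S_n]$. The *Fourier transform* maps $e_{\Theta\Xi}$ to $|\Theta\rangle|\Xi\rangle$.

The *Schur transform* realizes the decomposition $V^{\otimes n}=\bigoplus_\lambda S^\lambda\otimes V_\lambda$. It uses Young's basis of $S^\lambda$ and an orthonormal Gelfand–Tsetlin basis of the $\mathrm U(N)$-module $V_\lambda$, labeled by semistandard tableaux. Permutations and tableaux are stored as lists of $n$ entries.

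**Theorem 8.** *For all $n$ and $0<\varepsilon<1/2$ there are explicit circuits of one- and two-qubit gates which perform, with error at most $\varepsilon$ in operator norm,*

(i) *the Fourier transform over $S_n$, with $n^{3/2}\,\mathrm{polylog}(n/\varepsilon)$ gates;*

(ii) *the Schur transform on $(\mathbb C^N)^{\otimes n}$, for any $N$, with $n^{3/2}\,\mathrm{polylog}(n/\varepsilon)+n\,\mathrm{polylog}(nN)$ gates.*

**Remark.** The exponent $3/2$ is also that of Tiskin's algorithm [20] for the classical Robinson–Schensted correspondence. We do not claim that it is optimal, and we have not optimized the logarithmic factors. For fixed $N$ the circuit of Ref. [5] is nearly linear in $n$ and remains preferable.

*Proof.* (i) Let $A$ be the reduction of Lemma 7. Left multiplication acts on the first index of $e_{\Theta\Xi}$. Schur's lemma therefore gives

$$
A\,e_{\Theta\Xi}=|\Theta\rangle\otimes\chi_\Xi,
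$$

with vectors $\chi_\Xi$ independent of $\Theta$. Write $R=R_\lambda$ and $C=C_\lambda$. Apply $A$, move $\Theta$ to an output register, write $R$ in its place, and undo $A$. Then invert the group element, which interchanges the two indices. Repeat the first step with $C$ in place of $R$. Together these steps give

$$
e_{\Theta\Xi}\;\mapsto\;|\Theta\rangle\,e_{R\Xi}\;\mapsto\;|\Theta\rangle\,e_{\Xi R}\;\mapsto\;|\Theta\rangle|\Xi\rangle\,e_{CR}.
$$

After one more inversion it remains to erase $e_{RC}$. Equivalently, we have to prepare this state from $\lambda$.

A conventional Young operator does this. Let $\pi$ be the permutation with $\pi C=R$, and consider

$$
Y=\sum_{\sigma,\tau}\operatorname{sgn}(\tau)\,\sigma\tau\pi, \tag{6}
$$

where $\sigma$ and $\tau$ run over the row and column groups of $R$. This is the row symmetrizer of $R$, times $\pi$, times the column antisymmetrizer of $C$. By (B) it is a positive multiple of $\langle v_R,\pi v_C\rangle\,e_{RC}$. The matrix element is positive. Indeed, $\pi$ has a reduced word leading from $C$ to $R$ through standard tableaux, and only the product of the second terms in (1) reaches $v_R$.

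The terms in (6) are distinct permutations, and the factors are easily recovered from the product: $\tau(i)$ is the entry of $R$ in the row of $\sigma\tau(i)$ and the column of $i$. We prepare uniform superpositions of $\sigma$ and $\tau$ from their inversion tables, which range over products of intervals. The conversion between a permutation and its inversion table takes $\tilde O(n)$ gates by merge sorting. Then we attach the sign, multiply, and uncompute the factors. This prepares $e_{RC}$ with $\tilde O(n)$ gates and proves (i).

(ii) A basis state of $V^{\otimes n}$ is a word. Sorting converts it into the sorted word, with letter multiplicities $\mu$, and a coset $gS_\mu$ of the corresponding Young subgroup. Replace the coset by the uniform superposition of its elements, as above, and apply (i). The second tableau register is now $S_\mu$-invariant. It is thus a combination of the vectors $v_Z$ with horizontal strips of sizes $\mu$, and these $Z$ are the semistandard tableaux.

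To convert $v_Z$ into the label $|Z\rangle$, scan the positions and absorb each box into the current horizontal strip. Each absorption is the inverse of a transfer with $b=0$ and costs $\tilde O(m)$ gates. When the letter changes, move the finished strip to a register reserved for that position. At the end, sort the contents of these registers into one tableau and fill in the letters. The scan costs $\tilde O(nm)$ gates, and only the first and last steps involve $N$.

The resulting map intertwines the action of $S_n$. The part of $Z$ with letters at most $i$ gives the symmetry type of the tensor factors carrying these letters. By Schur–Weyl duality this is the $\mathrm U(i)$-type of the state. Hence the $Z$ label a Gelfand–Tsetlin basis. ∎

We close with three consequences.

**Corollary 9.** *Up to factors polylogarithmic in $n$, $N$, $1/\varepsilon$ and $2+|t|$, each of the following takes $n^{3/2}$ gates:*

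(i) *the projective measurement of the complete set of Hermitian Young operators $P_\Theta$ on $V^{\otimes n}$;*

(ii) *the action of an arbitrary permutation in Young's orthogonal form, i.e. the change between the multiplet bases for two orderings of the quarks;*

(iii) *the time evolution $\exp\big(-\mathrm it\sum_{i<j}(i\ j)\big)$ on $V^{\otimes n}$.*

*Proof.* For (i) apply the Schur transform, copy $\Theta$, and undo the transform. For (ii) adjoin the tableau $R_\lambda$ and conjugate left multiplication by the Fourier transform. For (iii) note that the sum of all transpositions acts on $S^\lambda$ as the sum of the contents of $\lambda$. ∎

In (ii) and (iii) the circuits have asymptotically fewer gates than there are pairs of quarks.

## Appendix

We prove Lemma 2. Equations (1) and (2) make sense on the span of all orderings $z$ of any real numbers $x_1<\dots<x_h$ with gaps at least one. They depend continuously on these numbers. For the contents of $D$, the standard tableaux span the invariant subspace $S^D$. We may therefore assume that all gaps exceed one, and take a limit at the end.

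Write vectors as $\sum_z\psi(z)f(z)\,v_z$, where $\psi(z)=\prod_{i<j}\big(1+1/(z_j-z_i)\big)^{1/2}$. Then (1) becomes

$$
(s_if)(z)=\frac1d\,f(z)+\Big(1-\frac1d\Big)f(s_iz),\qquad d=z_{i+1}-z_i .
$$

This is the usual polynomial action of the degenerate affine Hecke algebra. It commutes with multiplication by functions symmetric in $z_i$ and $z_{i+1}$.

Put $\Delta(z_1,\dots,z_k)=\prod_{i<j}(z_j-z_i-1)$, and abbreviate $\Delta=\Delta(z_1,\dots,z_{b+1})$. For $i\le b$, direct substitution gives $s_i\Delta=-\Delta$ and

$$
s_i\,\frac{\Delta}{u-z_{i+1}}=-\frac{\Delta}{u-z_i}\cdot\frac{u-z_{i+1}-1}{u-z_{i+1}} .
$$

Iterating, we find

$$
s_1\cdots s_b\,\frac{\Delta}{u-z_{b+1}}=(-1)^b\,\Delta\;\frac{\prod_{j=2}^{b+1}(u-z_j-1)}{\prod_{j=1}^{b+1}(u-z_j)} .
$$

Let $G(z)=\prod_{k=1}^b(u_k-z)$ with generic parameters $u_k$. Multiply both sides by $-G(u)/\prod_{j=1}^{b+1}(u-z_j-1)$, which is symmetric in the $z_j$, and sum the residues at $u=z_1,\dots,z_{b+1}$. The right-hand side decays like $u^{-2}$, and its only other pole is at $u=z_1+1$. Hence

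$$
s_1\cdots s_b\,\big[G(z_{b+1})\,\Delta(z_1,\dots,z_b)\big]=G(z_1+1)\,\Delta(z_2,\dots,z_{b+1}).
$$

Divide this identity by $\prod_{j\le b+1}G(z_j)$ and use it once for each of the $a$ boxes of the horizontal strip. We see that the exchange maps

$$
\frac{\Delta(z_1,\dots,z_b)}{\prod_{j\le b}G(z_j)}\;\longmapsto\;\prod_{k=1}^bB(u_k)\cdot\frac{\Delta(z_{a+1},\dots,z_h)}{\prod_{j>a}G(z_j+1)},\qquad B(u)=\prod_{i=1}^h\frac{u-x_i-1}{u-x_i}. \tag{7}
$$

Now compare with (2). Up to the factor $\sqrt{a!\,b!}$, the coordinate of the left-hand side of (7) on the tableau with vertical strip $I\subseteq\{1,\dots,h\}$ is

$$
\prod_{\substack{i,i'\in I\\ i<i'}}(x_{i'}-x_i)\;\prod_{i\in I}\frac{\sqrt{q_i}}{G(x_i)} .
$$

For the right-hand side we get $\prod_kB(u_k)$ times the same expression with $\sqrt{p_i}/G(x_i+1)$ in place of $\sqrt{q_i}/G(x_i)$. By Cauchy's determinant formula, (7) therefore reads

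$$
\bigwedge_{k=1}^b\Big(\sum_i\frac{\sqrt{q_i}}{u_k-x_i}\,e_i\Big)\;\longmapsto\;\bigwedge_{k=1}^b\Big(B(u_k)\sum_j\frac{\sqrt{p_j}}{u_k-x_j-1}\,e_j\Big).
$$

The residue of $B$ at $x_i$ is $-q_i$. Taking residues at $u_k=x_{i_k}$ shows that the exchange is $\bigwedge^bU$, with $U$ as in (3). The case $b=1$ shows that $U$ is orthogonal.

If $x_i-x_j$ decreases to one, then $p_j$ and $q_i$ tend to zero. All entries of row $j$ and column $i$ other than $U_{ji}$ then vanish. The entry $U_{ji}$ is negative along the way, so it tends to $-1$. This proves (i).

For (ii) let the horizontal strip come first, and let $i\notin I$. By (2), the scalar product of the tableaux with vertical strips $I$ and $I\cup\{i\}$ is

$$
\frac{(-1)^{\#\{j\in I:\,j<i\}}}{\sqrt{a(b+1)}}\prod_{j\notin I\cup\{i\}}\Big(1+\frac1{x_i-x_j}\Big)^{1/2}\prod_{j\in I}\Big(1-\frac1{x_j-x_i}\Big)^{1/2}
=(-1)^{\#\{j\in I:\,j<i\}}\sqrt{\frac{p_i}{a(b+1)}} .
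$$

These are the matrix elements claimed in (ii). For $b=0$ the antisymmetrization is the identity, which gives $\sum_ip_i=h$. ∎
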